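\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathbf m}
\newcommand{\s}{\mathbf s}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\def\<{\langle}
\def\>{\rangle}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
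\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title[Metastability under H\"ormander's condition]{Hypocoercivity and metastability at low temperature under H\"ormander's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider diffusions with a Gibbs invariant measure $e^{-2f/h}dx$ that satisfy H\"ormander's bracket condition. We assume no kinetic structure, no supersymmetry and no Kalman condition. For an arbitrary smooth confining $f$, we prove that the $k$-th eigenvalue of the generator equals $e^{-2S_k/h}$ up to powers of $h$, where $S_k$ is the depth of the $k$-th deepest well. For Morse functions we prove the Eyring--Kramers formula as soon as the unstable curves of the saddle points leave their energy level, even if the linearized noise never reaches the unstable direction. Finally, we show that at saddle points with no linear instability the prefactor need not behave like a power of $h$, even for polynomial coefficients.
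\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations}

A system in contact with a heat bath at temperature $h$ is commonly described by a stochastic differential equation
\begin{equation}\label{eq:SDE}
dx_t=X_0(x_t)\,dt+\sqrt{2h}\sum_{j=1}^{d'}X_j(x_t)\circ dB^j_t
\end{equation}
which leaves a Gibbs measure $d\mu=e^{-2f/h}dx$ invariant. Its generator is
\begin{equation}\label{eq:L}
L=X_0+h\sum_{j=1}^{d'}X_j^2 .
\end{equation}
The bath usually acts on few variables, so $L$ is not elliptic. The model case is the Langevin dynamics
\[
X_0=p\cdot\p_q-(\nabla U(q)+p)\cdot\p_p,\qquad X_j=\p_{p_j},\qquad 2f=U(q)+\tfrac12|p|^2,
\]
for which the adjoint of $-hL$ is conjugate to the semiclassical Kramers--Fokker--Planck (KFP) operator.

As $h\to0$, one expects each well of $f$ of depth $S$ to produce an eigenvalue of $-L$ of size $e^{-2S/h}$, and the rest of the spectrum to lie far above. This is the Arrhenius law. The Eyring--Kramers formula, in the form predicted by Langer \cite{La}, gives the prefactor. For reversible elliptic diffusions these statements were proved in \cite{HKS,BGK,HKN}, and for non-reversible elliptic ones in \cite{LMS,LM,LS}.

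In the degenerate case the known proofs use additional structure. H\'erau, Hitrik and Sj\"ostrand \cite{HHS1,HHS2}, and then Bony, Le Peutrec and Michel \cite{BLM}, need two dynamical hypotheses. The first, called (Harmo) in \cite{BLM}, is a Kalman condition on the linearization at each critical point. The second, (Hypo), requires dissipation in bounded time along every nonconstant orbit of the conservative flow. Sharp transition times were obtained for the second and third order Langevin dynamics in \cite{LRS,WZ}, and an Arrhenius law for KFP operators with general potentials in \cite{NSW}.

Delande \cite{De} went beyond (Harmo) for kinetic operators, made of a transport term $\alpha(x,v)\cdot\p_x+\beta(x,v)\cdot\p_v$ and an Ornstein--Uhlenbeck operator in $v$. Using the method of \cite{DMS}, he localized the low spectrum when the Gaussian average of $\alpha\alpha^T$ is positive definite, under several further conditions. He then proved formulas of the form $Ch^{\nu}e^{-2S/h}$ in three situations where a WKB construction can be completed. His paper leaves two questions open: for which coefficients does the Arrhenius law hold, and is there an Eyring--Kramers formula in general? We address both for all operators \eqref{eq:L} satisfying H\"ormander's condition.

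\subsection{Main results}

Let $M=\T^{d_0}\times\R^{d-d_0}$, where $\T=\R/2\pi\Z$ and $0\le d_0\le d$. The $X_j$ are smooth real vector fields on $M$ which may depend on $h\in(0,h_0]$. We write $\|\cdot\|$ and $\<\cdot,\cdot\>$ for the norm and scalar product of $L^2(\mu)$, $\|\cdot\|_1$ for the norm of $L^1(\mu)$, and $\|u\|_K=\|\one_Ku\|$.

\begin{assumption}\label{A1}
The function $f$ is smooth and independent of $h$. It tends to $+\infty$ at infinity, has no critical point outside a compact set, and $e^{-2f/h_0}$ is integrable. For each $h$, we have $\int L\varphi\,d\mu=0$ for all $\varphi\in C_c^\infty(M)$, and $Lf\le C_h(1+|f|)$.
\end{assumption}

The last inequality rules out explosion in \eqref{eq:SDE}, and $\mu$ is then invariant by Echeverr\'ia's theorem \cite[Theorem 4.9.17]{EK}. Thus $e^{tL}u(x)=\E_xu(x_t)$ is a strongly continuous contraction semigroup on $L^1(\mu)$ and on $L^2(\mu)$. Its generator on $L^2(\mu)$ is still denoted by $L$. The operator $P$ of \cite{De} is unitarily equivalent to $-hL^*$.

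Let $\mathfrak B_r$ be the family of brackets $[X_{i_1},[X_{i_2},\dots,X_{i_l}]\dots]$ with $1\le l\le r$ and indices in $\{0,\dots,d'\}$, from which the single field $X_0$ is removed.

\begin{assumption}\label{A2}
On every compact set $K$, each derivative of each $X_j$ is bounded by a power of $h^{-1}$, and there exist $r,N,c>0$ such that
\[
\sum_{Y\in\mathfrak B_r}(Y(x)\cdot\xi)^2\ge ch^N|\xi|^2\qquad\text{for all }x\in K,\ \xi\in\R^d,\ h\in(0,h_0].
\]
\end{assumption}

For fields independent of $h$, this is exactly the parabolic H\"ormander condition. The field $X_0$ has to be removed, as the rotation of a circle shows. The factor $h^N$ allows, for instance, a friction equal to any power of $h$.

The next assumption only concerns the return from infinity. It is removed in Corollary \ref{cor}.

\begin{assumption}\label{A3}
There exist a compact set $K$ and $N_0>0$ such that, for small $h$, with $T_0=h^{-N_0}$, every solution $u(t)=e^{tL}u_0$ with $u_0$ bounded satisfies
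\[
\|u(T_0)\|^2\le h^{-N_0}\Big(\|u_0\|^2-\|u(T_0)\|^2+\int_0^{T_0}\|u(t)\|_K^2\,dt\Big).
\]
\end{assumption}

It is automatic if $M$ is compact. By the energy identity \eqref{eq:energy}, it also holds if
\begin{equation}\label{eq:hardy}
\|u\|^2\le h^{-N}\Big(\sum_{j\ge1}\|X_ju\|^2+\|u\|_K^2\Big)\qquad\text{for all bounded smooth }u.
\end{equation}

For $\ell>0$, an \emph{$\ell$-well} is a connected component $\Omega$ of a set $\{f<c+\ell\}$ such that $\min_\Omega f=c$. The $\ell$-wells are disjoint, and their number $n(\ell)$ is finite and non-increasing (see Appendix \ref{app:wells}). We set
\[
S_k=\sup\{\ell>0:\ n(\ell)\ge k\},\qquad \sup\emptyset=0,
\]
so that $+\infty=S_1>S_2\ge S_3\ge\dots\ge0$. For a Morse function, the nonzero $S_k$ are the usual heights $S(\m)$ of \cite{HHS2,BLM,De}. In general they are the lengths of the bars of degree zero in the bar code of $f$, whose role for Witten Laplacians is studied in \cite{LNV}.

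If $k\ge2$ and $S_k>S_{k+1}$, there are exactly $k$ $S_k$-wells $\Omega_1,\dots,\Omega_k$. For $k=1$ we put $\Omega_1=M$. We set $f_i=\min_{\Omega_i}f$ and denote by $\Pi_k$ the orthogonal projector onto the span of the $\one_{\Omega_i}$.

\begin{theorem}\label{thm:1}
Suppose that Assumptions \ref{A1}--\ref{A3} hold, and let $k\ge1$ satisfy $S_k>S_{k+1}$. There exist $N,C>0$ such that, with
\[
t_-=h^{-N}e^{2S_{k+1}/h},\qquad t_+=h^{N}e^{2S_k/h},
\]
the following holds for $h$ small enough.
\begin{itemize}
\item[$i)$] For all $t\in[t_-,t_+]$, we have $\|e^{tL}-\Pi_k\|\le h$.
\item[$ii)$] The spectrum of $-L$ in $\{\Re z<1/t_-\}$ consists of $k$ eigenvalues, counted with algebraic multiplicity. Their spectral projector $\Pi$ satisfies, for all $t\ge0$,
\[
\|\Pi-\Pi_k\|\le Ch,\qquad\|L\Pi\|\le 1/t_+,\qquad\|e^{tL}(1-\Pi)\|\le Ce^{-t/t_-}.
\]
\end{itemize}
Consequently, let $0=\lambda_1,\lambda_2,\dots$ be the eigenvalues of $-L$ ordered by real part. For every $k\ge2$ with $S_k>0$ there exists $N$ such that, for small $h$,
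\begin{equation}\label{eq:arr}
h^Ne^{-2S_k/h}\le\Re\lambda_k\le|\lambda_k|\le h^{-N}e^{-2S_k/h}.
\end{equation}
\end{theorem}

Nothing is assumed about the critical points of $f$, which may be flat or infinite in number. If $f$ has finitely many local minima, then $S_{k+1}=0$ for some $k$, and $ii)$ gives a polynomial spectral gap. The exponent $N$ is not explicit, in contrast with the gaps found in \cite{HHS1,De} for the classes treated there.

We now turn to the prefactor.

\begin{assumption}\label{A4}
The function $f$ is Morse, and the $X_j$ are smooth in $(x,h)\in M\times[0,h_0]$.
\end{assumption}

Let $b=X_0$ and $a=\sum_{j\ge1}X_jX_j^T$, both evaluated at $h=0$. The leading term of the equation expressing the invariance of $\mu$ is
\begin{equation}\label{eq:eik}
b\cdot\nabla f=-2\nabla f\cdot a\nabla f\le0 .
\end{equation}
In particular $b$ vanishes at the critical points of $f$. A \emph{saddle point} is a critical point $\s$ of index one. We set
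\[
\omega(\s)=\max\{\Re z:\ z\in\operatorname{spec}Db(\s)\},\qquad
\kappa(\s)=\frac{\omega(\s)}{2\pi|\det\Hess f(\s)|^{1/2}} .
\]
By Lemma \ref{lem:lin}, $\omega(\s)\ge0$, and if $\omega(\s)>0$ the unstable manifold of $\s$ for $b$ is a curve.

\begin{assumption}\label{A5}
If $\omega(\s)>0$, neither branch of the unstable curve of $\s$ is contained in $\{f=f(\s)\}$.
\end{assumption}

By \eqref{eq:eik}, this only asks that $a\nabla f$ be nonzero at one point of each branch. It follows from (Hypo). It cannot be dropped, as Subsection \ref{ssec:weak} shows.

Fix $k\ge2$ with $S:=S_k>S_{k+1}$. Let $c$ be one of the values $f_i$, and let $\sigma=c+S$. A component $C$ of $\{f<\sigma\}$ is called \emph{deep}, \emph{critical} or \emph{shallow} according as $\min_Cf$ is less than, equal to or greater than $c$. The critical components are the $\Omega_i$ with $f_i=c$. Each saddle point $\s$ of level $\sigma$ is adjacent to two components $C_\s^\pm$, which may coincide. For functions $g,g'$ on the set of components, put
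\[
\cE_c(g,g')=\sum_{f(\s)=\sigma}\kappa(\s)\big(g(C_\s^+)-g(C_\s^-)\big)\big(g'(C_\s^+)-g'(C_\s^-)\big).
\]
For $f_i=c$, let $g_i$ minimize $\cE_c(g,g)$ among the functions equal to $1$ on $\Omega_i$ and to $0$ on the deep components and on the other critical ones. By truncation we can take $0\le g_i\le1$. Define the $k\times k$ matrix $\cM$ by
\[
\cM_{ij}=\begin{cases}Z_i^{-1}\cE_{f_i}(g_i,g_j)&\text{if }f_i=f_j,\\0&\text{otherwise,}\end{cases}
\qquad Z_i=\sum_{\m\in\Omega_i,\ f(\m)=f_i}(\det\Hess f(\m))^{-1/2}.
\]
It does not depend on the choice of the minimizers, and its eigenvalues are nonnegative. Weighted graphs of this kind appear in \cite{Mi} and \cite[Section 6]{BLM}.

\begin{theorem}\label{thm:2}
Suppose that Assumptions \ref{A1}--\ref{A5} hold. As $h\to0$, the numbers $e^{2S/h}\lambda_j$, $1\le j\le k$, converge to the eigenvalues of $\cM$, with multiplicities.
\end{theorem}

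Suppose for instance that $f$ has a unique minimum point $\m$ in $\Omega_i$, and that every separating saddle point on $\p\Omega_i$ leads to a deep component. Then the corresponding eigenvalue is
\begin{equation}\label{eq:EK}
\lambda=\Big(\sum_\s\frac{\omega(\s)}{2\pi}\,\frac{(\det\Hess f(\m))^{1/2}}{|\det\Hess f(\s)|^{1/2}}+o(1)\Big)e^{-2S/h},
\end{equation}
where the sum runs over these saddle points. In general, if all the $\omega(\s)$ are positive, the kernel of $\cM$ has one dimension for each component of a set $\{f\le c+S\}$ on which $\min f=c$. Its dimension is thus $\#\{j:S_j>S\}$, and every $\lambda_j$ with $S_j=S$ is equivalent to a positive multiple of $e^{-2S/h}$.

Under (Harmo) and (Hypo), formula \eqref{eq:EK} is the leading term of the full expansion of \cite{BLM}. The point of Theorem \ref{thm:2} is that the formula holds without these hypotheses, and without solving any eikonal or transport equation.

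If all the $\omega(\s)$ in \eqref{eq:EK} vanish, Theorems \ref{thm:1} and \ref{thm:2} say that the prefactor tends to zero and is bounded below by a power of $h$. They do not give an equivalent. In one such case, Delande finds an exact power of $h$ \cite[Section 4.2]{De}. Our last result shows that no formula of that type holds in general.

\begin{theorem}\label{thm:3}
There is an operator $L$ on $\T\times\R^6$ satisfying Assumptions \ref{A1}--\ref{A5}, whose coefficients are polynomials in $h$, in $z\in\R^6$ and in $(\cos x,\sin x)$, such that $f$ has two minima and
\[
\frac{\ln\big(e^{2S_2/h}\lambda_2\big)}{\ln h}\quad\text{has no limit as }h\to0 .
\]
\end{theorem}

\subsection{Metastability}

Hypoelliptic operators may have essential spectrum at the origin, as some oscillator chains do \cite{HM}. A hypothesis like Assumption \ref{A3} is therefore needed for spectral statements. For the process itself it can be replaced by a mild condition on $f$ alone:
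\begin{equation}\label{eq:mild}
|\nabla f|\ge1/C\quad\text{and}\quad|\Hess f|\le C|\nabla f|^2\quad\text{outside a compact set.}
\end{equation}

\begin{corollary}\label{cor}
Suppose that Assumptions \ref{A1} and \ref{A2} hold, together with either Assumption \ref{A3} or \eqref{eq:mild}. Let $S_k>S_{k+1}$.
\begin{itemize}
\item[$i)$] For every $C_0>0$ there exists $N$ such that, for small $h$, bounded $u_0$ and $t_-\le t\le\min(t_+,e^{C_0/h})$,
\[
\|e^{tL}u_0-\Pi_ku_0\|\le h\|u_0\|+e^{-C_0/h}\|u_0\|_\infty .
\]
\item[$ii)$] Suppose also that $k\ge2$ and that Assumptions \ref{A4} and \ref{A5} hold. If $x_0$ has law $\mu(\,\cdot\,|\,\Omega_i)$ and $f_j=f_i$, then for every $t>0$,
\[
\lim_{h\to0}\Pb\big(x_{te^{2S/h}}\in\Omega_j\big)=(e^{-t\cM})_{ij}.
\]
\end{itemize}
\end{corollary}

The proof of Theorem \ref{thm:1} starts from a simple observation. On cubes of side $h$ the Gibbs weight is essentially constant, and hypoellipticity costs only a power of $h$, which is negligible next to the barriers. We chain a space-time Poincar\'e inequality on such cubes along paths, as in \cite{HKS}. The use of space-time Poincar\'e inequalities for hypocoercivity comes from \cite{AAMN,CLW}. See \cite{ADG} for local versions with several commutators, and \cite{BL} for spectral gaps deduced from uniform H\"ormander inequalities in a regime without metastability.

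For Theorem \ref{thm:2}, we let the semigroup itself produce quasimodes. They are very accurate by Theorem \ref{thm:1}, and bounded by the maximum principle. We can therefore pair them with crude test functions, in the spirit of \cite{LMS,LS,LRS} and of the reactive flux formula \cite{Ch}.

Section \ref{sec:hypo} contains the hypocoercive estimates and the proof of Theorem \ref{thm:1}. Section \ref{sec:ex} gives examples and proves Theorem \ref{thm:3}. In Section \ref{sec:loc} we compute the flux through a saddle point. Section \ref{sec:glob} assembles these fluxes and proves Theorem \ref{thm:2} and Corollary \ref{cor}. Throughout, $h$ is small, and the constants $N,C,c>0$ are independent of $h$ and may change from line to line.

\section{Hypocoercive estimates}\label{sec:hypo}

Since $L$ is real, we work with real functions. Let $u_0$ be bounded and $u(t)=e^{tL}u_0$. Then $u$ solves $\p_tu=Lu$ in the sense of distributions, so it is smooth for $t>0$ by H\"ormander's theorem \cite{Ho}. For $0<t<t'$, the process $u(t'-s,x_s)$, $0\le s\le t'-t$, is a bounded martingale. Computing its variance for the stationary process gives
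\begin{equation}\label{eq:energy}
\|u(t)\|^2-\|u(t')\|^2=2h\int_t^{t'}\sum_{j\ge1}\|X_ju(s)\|^2ds ,
\end{equation}
and this extends to $t=0$ by continuity.

Our only analytic tool is the following inequality, proved in Appendix \ref{app:tech}. We write $Q_\rho=(-\rho,\rho)^n$.

\begin{proposition}\label{prop:poinc}
Given $n,d',r$, there exist $q,N$ with the following property. Let $\Theta\ge2$, and let $Y_0,\dots,Y_{d'}$ be smooth real vector fields on $Q_3$ with $C^q$ norms at most $\Theta$. Assume that their brackets $Y$ of length at most $r$, now including $Y_0$, satisfy $\sum_Y(Y\cdot\xi)^2\ge\Theta^{-1}|\xi|^2$ on $Q_3$. Then, with $P=Y_0+\sum_{j\ge1}Y_j^2$, every $u\in C^\infty(Q_3)$ satisfies
\[
\inf_{c\in\R}\|u-c\|_{L^2(Q_1)}\le\Theta^N\Big(\sum_{j\ge1}\|Y_ju\|_{L^2(Q_2)}+\|Pu\|_{L^2(Q_2)}\Big).
\]
\end{proposition}

Let $Q(x)=x+(-h,h)^d$ and $I=(t-1,t+1)$. For $u$ smooth on $(t-3,t+3)\times M$, denote by $\bar u(x)$ its Lebesgue mean over $I\times Q(x)$, and set
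\[
\cD(u)=\int_{t-2}^{t+2}\Big(\sum_{j\ge1}\|X_ju\|^2+\|(\p_s-L)u\|^2\Big)ds .
\]

\begin{lemma}\label{lem:chain}
For every compact set $K$ there exists $N$ such that, whenever $x$ and $x'$ are joined by a path in $K\cap\{f\le E\}$,
\[
\|u-\bar u(x')\|^2_{L^2(I\times Q(x),\,ds\,dx)}\le h^{-N}e^{2E/h}\cD(u).
\]
\end{lemma}

\begin{proof}
Consider the fields $Y_0=X_0-\p_s$ and $Y_j=\sqrt hX_j$, in the variables $(s-t,(\,\cdot-x)/h)$. Their brackets other than $Y_0$ are the elements of $\mathfrak B_r$, up to powers of $\sqrt h$. These span the space directions, and $Y_0$ supplies the time direction. Proposition \ref{prop:poinc} thus applies with $\Theta$ a power of $h^{-1}$. Since $f/h$ varies by $O(1)$ on $x+(-2h,2h)^d$, this proves the case $x'=x$.

In general, take a shortest sequence $x=x_0,\dots,x_l=x'$ of points of the path such that consecutive points are at distance at most $h$. The points $x_0,x_2,x_4,\dots$ are $h$-separated, so $l=O(h^{-d})$. The set $Q(x_j)\cap Q(x_{j+1})$ has volume at least $h^d$. Hence the first case gives $|\bar u(x_j)-\bar u(x_{j+1})|^2\le h^{-N}e^{2E/h}\cD(u)$, and it remains to sum over $j$.
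\end{proof}

Fix $k$ with $S_k>S_{k+1}$. If $k=1$, we replace in this section $\Omega_1=M$ by $\{f<E\}$, with $E$ large and fixed. This changes $\Pi_1$ by $O(e^{-c/h})$. In all cases the $\Omega_i$ are now bounded. We choose a minimum point $\m_i$ of $f$ in $\Omega_i$ and note that
\begin{equation}\label{eq:mass}
ch^de^{-2f_i/h}\le\mu(\Omega_i)\le Ce^{-2f_i/h}.
\end{equation}

\begin{proposition}\label{prop:coer}
There exists $N_1$ such that, for $u_0$ bounded, $u(t)=e^{tL}u_0$ and $t\ge0$,
\[
\|u(t)\|^2\le3\exp\big(-th^{N_1}e^{-2S_{k+1}/h}\big)\|u_0\|^2+h^{-N_1}\sup_{s\le t}\|\Pi_ku(s)\|^2 .
\]
\end{proposition}

\begin{proof}
Let $K$ be given by Assumption \ref{A3}, enlarged so as to contain the $\Omega_i$. Let $t\ge4$ and $a_i=\bar u(\m_i)$. We apply Lemma \ref{lem:wells} $iii)$ with $\ell=S_{k+1}+h$. Each $x\in K$ is joined within $\{f<f(x)+\ell\}$ to some $\m_i$ with $f_i\le f(x)$, and these paths stay in a fixed compact set. We multiply the estimate of Lemma \ref{lem:chain} by $e^{-2f(x)/h}$ and obtain
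\begin{equation}\label{eq:cube}
\int_I\|u-a_i\|^2_{Q(x)}\,ds\le h^{-N}e^{2S_{k+1}/h}\cD(u).
\end{equation}
Moreover $\mu(Q(x))\le C\mu(\Omega_i)$, by \eqref{eq:mass} and $f_i\le f(x)$. Covering $K$ by $O(h^{-d})$ such cubes gives
\[
\int_I\|u\|_K^2\,ds\le h^{-N}\Big(e^{2S_{k+1}/h}\cD(u)+\sum_ia_i^2\mu(\Omega_i)\Big).
\]
When $x\in\Omega_i$, Lemma \ref{lem:wells} $iii)$ allows us to use that same index $i$. Hence \eqref{eq:cube} also holds with $\Omega_i$ in place of $Q(x)$. Since $a_i\one_{\Omega_i}=\one_{\Omega_i}\Pi_ku+\Pi_k(\one_{\Omega_i}(a_i-u))$, this bounds $a_i^2\mu(\Omega_i)$, and we get
\begin{equation}\label{eq:obs}
\int_I\|u\|_K^2\,ds\le h^{-N}\Big(e^{2S_{k+1}/h}\cD(u)+\int_I\|\Pi_ku\|^2ds\Big).
\end{equation}

Put $y(t)=\|u(t)\|^2$. This function is non-increasing, and $2h\cD(u)=y(t-2)-y(t+2)$ by \eqref{eq:energy}. Now let $t\ge0$ and $T_1=T_0+6$. We apply Assumption \ref{A3} on $[t+4,t+4+T_0]$, and we cover this interval by $O(T_0)$ intervals $I$ centered in it. Then \eqref{eq:obs} yields
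\[
y(t+T_1)\le A\big(y(t)-y(t+T_1)\big)+h^{-N}\sup_{s\le t+T_1}\|\Pi_ku(s)\|^2,\qquad A=h^{-N}e^{2S_{k+1}/h}.
\]
By induction, $y(jT_1)\le(\frac A{1+A})^jy(0)+h^{-N}\sup_{s\le jT_1}\|\Pi_ku(s)\|^2$. We conclude by taking $j=\lfloor t/T_1\rfloor$.
\end{proof}

\begin{lemma}\label{lem:inv}
There exist $N,c>0$ such that, for all $t\ge0$,
\[
\|(e^{tL}-1)\Pi_k\|+\|\Pi_k(e^{tL}-1)\|\le\big(th^{-N}e^{-2S_k/h}\big)^{1/2}+e^{-c/h}.
\]
\end{lemma}

\begin{proof}
If $k=1$, let $\varphi_1=1$. Otherwise let $\varphi_i=\one_{\Omega_i}\,\chi((f_i+S_k-f)/h)$, where $\chi\in C^\infty(\R,[0,1])$ vanishes on $(-\infty,1/2]$ and equals $1$ on $[1,\infty)$. Then $\varphi_i\in C_c^\infty$, and $L\varphi_i=O(h^{-N})$ is supported in $\{f\ge f_i+S_k-h\}$. In both cases \eqref{eq:mass} gives
\[
\|\varphi_i-\one_{\Omega_i}\|^2\le e^{-c/h}\mu(\Omega_i),\qquad\|L\varphi_i\|_1\le h^{-N}e^{-2S_k/h}\mu(\Omega_i).
\]
Let $U$ be either $e^{tL}$ or its adjoint. Since $U$ is a contraction and $|\varphi_i|\le1$,
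\[
\|U\varphi_i-\varphi_i\|^2\le2\<\varphi_i-e^{tL}\varphi_i,\varphi_i\>\le2\|\varphi_i-e^{tL}\varphi_i\|_1\le2t\|L\varphi_i\|_1 .
\]
The result follows because the $\mu(\Omega_i)^{-1/2}\one_{\Omega_i}$ form an orthonormal basis of $\Ran\Pi_k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}

If the exponent $N$ in $t_\pm$ is large enough, the bound in Lemma \ref{lem:inv} is at most $h^{N_1+2}$ for $t\le t_+$. In particular $\|\Pi_ku(s)\|\le h^{N_1+2}\|u_0\|$ when $\Pi_ku_0=0$ and $s\le t_+$. By Proposition \ref{prop:coer} and the density of bounded functions, $\|e^{tL}(1-\Pi_k)\|=O(h^2)$ for $t\in[t_-,t_+]$. Together with Lemma \ref{lem:inv}, this proves $i)$.

Let $U=e^{t_-L}$. Since $\|U-\Pi_k\|\le h$, the circle $|z-1|=1/2$ lies in the resolvent set of $U$. The associated Riesz projector $\Pi$ satisfies $\|\Pi-\Pi_k\|=O(h)$, has rank $k$ and commutes with the semigroup. Moreover $\|U(1-\Pi)\|=O(h)$, and iterating gives $\|e^{tL}(1-\Pi)\|\le Ce^{-t/t_-}$. The spectrum of $-L$ on $\operatorname{Ker}\Pi$ therefore lies in $\{\Re z\ge1/t_-\}$.

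The space $\Ran\Pi$ is finite dimensional and invariant, so it is contained in the domain of $L$. On this space, Lemma \ref{lem:inv} gives $e^{tL}=1+O(h)$ for $0\le t\le t_+$. The identity $L\int_0^te^{sL}ds=e^{tL}-1$ then shows that $\|L\Pi\|\le Ch/t$ for these $t$. This proves $ii)$.

Finally, let $0<S_k<\infty$. Applying $ii)$ to the last index $j$ with $S_j=S_k$ gives the upper bound in \eqref{eq:arr}. Applying it to the last index $j$ with $S_j>S_k$ gives the lower bound. \qed

\section{Examples}\label{sec:ex}

\subsection{Example 1: a chain of oscillators with a single thermostat}

For $q,p\in\R^n$ and $\gamma>0$, let $U(q)=\sum_iV_i(q_i)+\sum_iW_i(q_{i+1}-q_i)$ and
\[
L=p\cdot\p_q-\nabla U\cdot\p_p+\gamma(h\p_{p_1}^2-p_1\p_{p_1}),\qquad 2f=U+\tfrac12|p|^2 .
\]
Assume that $U$ is a Morse function satisfying the conditions imposed on $f$ in Assumption \ref{A1} and in \eqref{eq:mild}. Assume also that no $W_i''$ vanishes to infinite order at any point. Assumptions \ref{A1} and \ref{A4} are then clear.

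Assumption \ref{A2} is classical, see \cite{CEHR}. Indeed, bracketing $\p_{p_i}$ with $X_0$ gives $\p_{q_i}$. Bracketing $X_0$ repeatedly with $\p_{q_i}$ gives the fields $W_i^{(l)}\p_{p_{i+1}}$, $l\ge2$, modulo those already obtained.

Assumption \ref{A5} always holds. If $f$ is constant on an orbit, then $p_1\equiv0$. So $q_1$ and $W_1'(q_2-q_1)$ are constant, which forces $q_2$ to be constant. Continuing along the chain shows that the orbit is an equilibrium.

Finally, $\omega(\s)$ is the positive root of $\det(\omega^2+\gamma\omega\diag(1,0,\dots,0)+\Hess U(\s))$. This root exists since the determinant is negative at $\omega=0$. Corollary \ref{cor} thus gives the Eyring--Kramers law for all these chains.

For instance, $U=q_1^2/2+(q_2^2-1)^2/4+(q_2-q_1)^4$ is a Morse function with two minima and one saddle point, at the origin. There the unstable coordinate $q_2$ is decoupled from the bath at linear order, so (Harmo) fails. We find $\omega=1$: the leading order of the transition rate does not depend on the friction.

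\subsection{Example 2: weak friction}\label{ssec:weak}

Take $n=1$, a symmetric double well $U$, and $\gamma=h^2$ in the previous example. Then $\omega(\s)>0$, but both branches of the unstable curve are homoclinic. All the other hypotheses of Corollary \ref{cor} hold. For the functions $\varphi_i$ of Lemma \ref{lem:inv}, $L\varphi_i$ is $O(h)$ and is supported in a set of area $O(h|\ln h|)$. Hence $\|L\varphi_i\|_1\le Ch|\ln h|e^{-2S/h}\mu(\Omega_i)$, and no transition occurs on the time scale $e^{2S/h}$. So Assumption \ref{A5} cannot be omitted.

\subsection{Example 3: a prefactor with no exponent}

We prove Theorem \ref{thm:3}. The idea is to rotate the velocity of a Langevin particle at a quasi-periodic rate, so that small divisors enter its effective diffusion coefficient.

\emph{The operator.} Let $x\in\T$ and $V(x)=\cos2x$. Let $y=(y_1,y_2,y_3)\in\C^3\simeq\R^6$, with arguments $\vartheta_1,\vartheta_2,\vartheta_3$. Put
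\[
\phi(y)=\Re(y_1^2+y_2^2),\qquad z=\sqrt h\,(y_1,y_2,e^{i\phi(y)}y_3),\qquad f=V(x)+\tfrac12|z|^2 .
\]
Then $S_2=2$ and $S_3=0$. The map $y\mapsto z$ has constant Jacobian, so $\mu$ is proportional to $e^{-2V/h}e^{-|y|^2}dx\,dy$. In this subsection we normalize it to a probability measure.

Let $v=\Re(e^{i\phi}y_3)$ and $\p_v=\sqrt h\,\p_{\Re z_3}$. Both are independent of $h$ in the variables $y$. For $\alpha\in\R$ and $\delta=h^{9/2}$, set
\begin{gather*}
\cN=-\Delta_y+2y\cdot\nabla_y,\qquad R=\p_{\vartheta_1}+\sqrt2\,\p_{\vartheta_2}+\alpha\,\p_{\vartheta_3},\qquad A=hv\p_x-V'(x)\p_v,\\
L=h(R-h\cN+\delta A).
\end{gather*}
The fields $R$ and $A$ are skew-symmetric and annihilate $f$, which gives Assumption \ref{A1}.

In the variables $(x,z)$, $L$ has the form \eqref{eq:L} with polynomial coefficients. Its noise fields are $h\p_{\Re z_3}$, $h\p_{\Im z_3}$ and the four fields $h\p+(\p\phi)(z)\p_{\vartheta_3}$, where $\p$ runs over the real derivatives in $z_1,z_2$. They span the $z$ directions, and the bracket of the first one with $X_0$ has component $h^7$ along $\p_x$. This gives Assumption \ref{A2}. The Gaussian inequality $\||y|u\|\le C(\|\nabla_yu\|+\|u\|)$ gives \eqref{eq:hardy}. Assumption \ref{A4} is clear, and Assumption \ref{A5} is void because $Db=0$ at $z=0$.

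\emph{The effective diffusion coefficient.} Let $\cS$ be the space of functions $u(y)$ such that $e^{-|y|^2/2}u$ is a Schwartz function. It contains $v$, and multiplication by $v$ and $\p_v$ act continuously on it. Take an orthonormal basis $(e_\nu)$ of Hermite polynomials, of degree $|\nu|$, that diagonalizes the $\p_{\vartheta_j}$. Then $\cN e_\nu=2|\nu|e_\nu$ and $Re_\nu=i\omega_\nu e_\nu$. Hence $L_0=-R-h\cN$ is invertible on the elements of $\cS$ with Gaussian mean zero, and its inverse is $O(h^{-1})$ as an operator on $\cS$.

Write $v=\sum v_\nu e_\nu$, and put $\chi=L_0^{-1}v$ and
\[
D(h,\alpha)=-\<\chi,v\>=\sum_\nu|v_\nu|^2\frac{2h|\nu|}{4h^2|\nu|^2+\omega_\nu^2}\ \ge\ ch .
\]
We claim that, for each $\alpha$,
\begin{equation}\label{eq:l2}
\lambda_2=(1+o(1))\,h^{11}D(h,\alpha)\,\lambda^0,
\end{equation}
where $\lambda^0$ is the first nonzero eigenvalue of $-L^0=-h\p_x^2+2V'\p_x$ on $\T$. By the classical Eyring--Kramers formula, or by Theorem \ref{thm:2}, $e^{4/h}\lambda^0$ has a positive limit.

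Let $\theta(x)$ be a real normalized eigenfunction for $\lambda^0$. We integrate the equation $h(e^{-2V/h}\theta')'=-\lambda^0e^{-2V/h}\theta$ from a zero of $\theta'$, and we use it again for the higher derivatives. This gives $\|\theta^{(j)}\|_1\le C\lambda^0h^{-j}$ for $j=1,2,3$.

Set $\psi_1=h\theta'\chi$, so that $L_0\psi_1=A\theta$. The Gaussian mean of $\p_v\chi$ is $2\<\chi,v\>$, so the Gaussian mean of $A\psi_1$ is $-hDL^0\theta$. We can therefore define $\psi_2=L_0^{-1}(A\psi_1+hDL^0\theta)$. With coefficients estimated in $\cS$, uniformly in $x$,
\[
\psi_2=\theta''O(1)+\theta'O(h^{-1}),\qquad A\psi_2=\theta'''O(h)+\theta''O(1)+\theta'O(h^{-1}).
\]
Since $L^*=h(L_0-\delta A)$, the function $\psi=\theta+\delta\psi_1+\delta^2\psi_2$ satisfies
\[
L^*\psi=-\delta^2h^2D\lambda^0\theta-h\delta^3A\psi_2,\qquad\|A\psi_2\|_1\le Ch^{-2}\lambda^0,\qquad\|\psi-\theta\|_1=o(1).
\]

Choose $\psi_0\in C^\infty(\T,[-1,1])$ equal to $1$ near $\pi/2$, with $\psi_0(x+\pi)=-\psi_0(x)$. Apply Theorem \ref{thm:1} with $k=2$, and let $w=e^{TL}\psi_0$ with $T=t_-/h^2$. Then $|w|\le1$ and $\|w-\psi_0\|=o(1)$. The functions of mean zero in $\Ran\Pi$ form the eigenspace of $\lambda_2$, which is thus real. Since $\psi_0$ has mean zero, $\|Lw+\lambda_2w\|=O(e^{-1/h^2})$. Theorem \ref{thm:1} applied to $L^0$ shows that $\|\theta-\psi_0\|=o(1)$, after fixing the sign of $\theta$. So $\<w,\theta\>$ and $\<w,\psi\>$ tend to $1$.

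A cutoff in $y$ justifies the identity $\<Lw,\psi\>=\<w,L^*\psi\>$, and $\|\psi\|\le e^{C/h}$. Therefore
\[
\lambda_2=(1+o(1))\big(\delta^2h^2D+O(\delta^3h^{-1})\big)\lambda^0 .
\]
As $D\ge ch$ and $\delta=h^{9/2}$, this is \eqref{eq:l2}.

\emph{Small divisors.} In terms of Bessel functions,
\[
e^{i\phi}=\sum_{k\in\Z^2}i^{k_1+k_2}J_{k_1}(|y_1|^2)J_{k_2}(|y_2|^2)e^{2i(k_1\vartheta_1+k_2\vartheta_2)} .
\]
Hence the frequencies $\omega_\nu$ for which $v_\nu\ne0$ are exactly the numbers $2k_1+2\sqrt2k_2\pm\alpha$, and $|k|\le|\nu|$. For $\alpha$ in the dense set $2\Z+2\sqrt2\,\Z$, one of them vanishes, so $D\ge c/h$. For almost every $\alpha$, the Borel--Cantelli lemma shows that they satisfy $|\omega_\nu|\ge c|\nu|^{-3}$. Since $v_\nu$ decays rapidly, we then have $D\le Ch$.

The function $D$ is continuous in $\alpha$. So for each $j\ge1$, the sets
\[
\{\alpha:\ \exists h<1/j,\ D(h,\alpha)>h^{-1/2}\}\quad\text{and}\quad\{\alpha:\ \exists h<1/j,\ D(h,\alpha)<h^{1/2}\}
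\]
are open and dense. By Baire's theorem, some $\alpha$ belongs to all of them. For this $\alpha$, \eqref{eq:l2} shows that the quotient in Theorem \ref{thm:3} has lower limit at most $21/2$ and upper limit at least $23/2$. \qed

\section{Local analysis near a saddle point}\label{sec:loc}

In this section Assumptions \ref{A1}, \ref{A4} and \ref{A5} hold, and $\s$ is a saddle point of level $\sigma$. We write $H=\Hess f(\s)$, $\Lambda=Db(\s)$, $a=a(\s)$ and $\omega=\omega(\s)$. We choose orthonormal coordinates $y=(y_1,y')$ in which $H=\diag(-\beta,H')$, with $\beta>0$ and $H'>0$. The component $C_\s^\pm$ is the one on the side $\pm y_1>0$. Expanding \eqref{eq:eik} to second order gives
\begin{equation}\label{eq:lyap}
H\Lambda+\Lambda^TH=-4HaH,\qquad\text{or equivalently}\qquad\Lambda H^{-1}+H^{-1}\Lambda^T=-4a .
\end{equation}
Under the scaling $x=\s+\sqrt h\,y$, the coefficients of $L$ and of its formal adjoint $L^*$ in $L^2(\mu)$ converge in $C^\infty_{\rm loc}$ to those of
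\[
L_\s=\Lambda y\cdot\nabla+a:\nabla^2,\qquad L_\s^*=\Lambda^*y\cdot\nabla+a:\nabla^2,\qquad\text{where }\Lambda^*=H^{-1}\Lambda^TH .
\]
These two operators are formally adjoint for the infinite measure $d\nu=e^{-y\cdot Hy}dy$.

\begin{lemma}\label{lem:lin}
We have $\omega\ge0$. If $\omega>0$, it is a simple eigenvalue of $\Lambda$, and the other eigenvalues have nonpositive real part. In that case there are vectors $e,\xi$ with $\Lambda e=\omega e$, $\Lambda^T\xi=\omega\xi$, $\xi\cdot e=1$, $e_1>0$ and $\xi_1>0$. Moreover
\begin{equation}\label{eq:v}
v:=\xi\cdot a\xi/\omega=-\tfrac12\xi\cdot H^{-1}\xi .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:lyap}, $y\cdot Hy$ is non-increasing along the flow of $\dot y=\Lambda y$. If $\omega<0$, letting $t\to+\infty$ gives $H\ge0$, which is false. Letting $t\to-\infty$ shows that $y\cdot Hy\le0$ on the unstable subspace. This subspace therefore meets $\{y_1=0\}$ trivially and has dimension at most one.

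If $\omega>0$, we can thus choose $e,\xi$ with $e_1>0$ and $\xi\cdot e=1$. Identity \eqref{eq:v} follows from \eqref{eq:lyap}. The inequalities $e\cdot He\le0$ and $\xi\cdot H^{-1}\xi\le0$ give $|\xi'\cdot e'|\le|\xi_1e_1|$. Since $\xi\cdot e=1$, we get $\xi_1>0$.
\end{proof}

Suppose that $\omega>0$. By the unstable manifold theorem, the unstable curve has a $C^1$ parametrization $\Gamma:\R\to\{f\le\sigma\}$ such that $\Gamma(0)=\s$, $\Gamma'(0)=e$, and each $t\mapsto\Gamma(re^{\omega t})$ is an orbit of $b$. For $r\ne0$, the point $\Gamma(r)$ is not a critical point of $f$. It therefore lies in the closure of exactly one component of $\{f<\sigma\}$, and this component depends on $r$ in a locally constant way. For small $\pm r>0$ it is $C_\s^\pm$. By \eqref{eq:eik} and Assumption \ref{A5},
\begin{equation}\label{eq:fall}
\Gamma(\pm r)\in C_\s^\pm\qquad\text{for all large }r>0 .
\end{equation}

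The next lemma is a variant of known results on the exit from an unstable equilibrium \cite{Ba}. We give a proof because center directions and degenerate noise are allowed here. Fix $\delta>0$. We multiply the $X_j$ by a compactly supported cutoff equal to $1$ near $\{f\le\sigma+\delta\}$, and we denote by $\tilde x_t$ the corresponding process. Let $\Sigma_h(z)$ be the matrix whose columns are the truncated fields $X_1,\dots,X_{d'}$ at the point $\s+z$.

\begin{lemma}\label{lem:traj}
Suppose that $\omega>0$. Let $\tilde x_0=\s+\sqrt h\,y$, where $y$ is independent of the Brownian motion and has a fixed density in $C_c^\infty$. Set
\[
\zeta=\xi\cdot y+\sqrt2\int_0^\infty e^{-\omega r}\,\xi\cdot\Sigma_0(0)\,dB_r .
\]
Fix $t_0>0$ and let $\tau=t_0+|\ln h|/(2\omega)$. As $h\to0$:
\begin{itemize}
\item[$i)$] $\tilde x_\tau\to\Gamma(e^{\omega t_0}\zeta)$ in probability;
\item[$ii)$] with probability tending to $1$, $f(\tilde x_t)<\sigma+\delta$ for all $t\le\tau$;
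\item[$iii)$] for $t\le\tau$, the law of $\tilde x_t$ has a Lebesgue density bounded by $h^{-N}$.
\end{itemize}
\end{lemma}

\begin{proof}
We lift the process to $\R^d$ and put $z_t=\tilde x_t-\s$. In It\^o form,
\[
dz=(\Lambda z+R(z)+O(h))dt+\sqrt{2h}\,\Sigma_h(z)dB,\qquad|R(z)-R(z')|\le C(|z|+|z'|)|z-z'| .
\]
Let $\rho_t=\sqrt h\,e^{\omega t}$ and $\gamma_t=\Gamma(\rho_t\zeta)-\s$. Then $\dot\gamma=\Lambda\gamma+R(\gamma)$ and $|\gamma_t|\le C\rho_t|\zeta|$. Duhamel's formula gives
\[
z_t-\gamma_t=\rho_t\eps_t+\int_0^te^{(t-r)\Lambda}\big(R(z_r)-R(\gamma_r)\big)dr,
\]
where
\[
\eps_t=e^{-\omega t}e^{t\Lambda}\Big(y-\frac{\gamma_0}{\sqrt h}\Big)+\sqrt2\,e^{-\omega t}\int_0^te^{(t-r)\Lambda}\Sigma_h(z_r)dB_r+O(\sqrt h).
\]
We have $e^{-\omega t}e^{t\Lambda}=e\,\xi^T+O(e^{-\omega t/2})$. Also $\gamma_0/\sqrt h\to\zeta e$ in mean square, and $z_r\to0$ in probability for each fixed $r$. By It\^o's isometry and the definition of $\zeta$, it follows that $\E|\eps_t|^2$ is bounded and tends to $0$ as $(h,t)\to(0,\infty)$.

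Let $D_t=|z_t-\gamma_t|/\rho_t$. Then $D_t\le|\eps_t|+J_t$, where $J_t=C\int_0^t\rho_r(|\zeta|+D_r)D_r\,dr$. As long as $J_t\le1$,
\[
J_t'\le C\rho_t\big((1+|\zeta|)J_t+|\zeta||\eps_t|+|\eps_t|^2\big).
\]
The measure $\rho_r\,dr$ has bounded mass on $[0,\tau]$, and its mass on any fixed interval tends to $0$. Hence $\E\int_0^\tau\rho_r(|\zeta||\eps_r|+|\eps_r|^2)dr\to0$. By Gronwall's lemma, $J_\tau\to0$ in probability. Since $\rho_\tau=e^{\omega t_0}$, this proves $i)$.

On $\{f\le\sigma+\delta\}$, \eqref{eq:eik} gives $Lf\le Ch$, and the martingale part of $f(\tilde x_t)$ has quadratic variation $O(ht)$. As $h\tau\to0$, Doob's inequality gives $ii)$.

Finally, let $\tilde L$ be the generator of $\tilde x_t$. Its Lebesgue adjoint maps $1$ to a function bounded uniformly in $h$. Hence $\int e^{t\tilde L}g\,dx\le e^{Ct}\int g\,dx$ for $g\ge0$. The density of $\tilde x_t$ is thus at most $Ch^{-d/2}e^{Ct}$, which gives $iii)$.
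\end{proof}

Fix $\theta\in C^\infty(\R,[0,1])$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. We regard it as a function of $y_1$. Then $e^{-y\cdot Hy}L_\s^*\theta$ is a Schwartz function, and for $W\in L^\infty(\R^d)$ we define the flux
\[
F_\s(W)=-\int W\,L_\s^*\theta\,d\nu .
\]

\begin{proposition}\label{prop:flux}
Let $w\in C^\infty(M,[0,1])$ and $w^\pm\in[0,1]$ depend on $h$. Assume that, for some $\delta>0$ and for all compact sets $K^\pm\subset C_\s^\pm$,
\[
\|Lw\|_{L^2(\{f\le\sigma+\delta\},\,dx)}=O(h^\infty),\qquad\|w-w^\pm\|_{L^2(K^\pm,\,dx)}=O(h^\infty).
\]
Then $F_\s\big(w(\s+\sqrt h\,\cdot)\big)=\pi^{d/2}\kappa(\s)(w^+-w^-)+o(1)$.
\end{proposition}

\begin{proof}
Passing to subsequences, we may assume that $w(\s+\sqrt h\,\cdot)$ has a weak-$*$ limit $W$ in $L^\infty$, and that $w^\pm$ have limits, still denoted by $w^\pm$. We must compute $F_\s(W)$. Let $\Phi$ be the standard normal distribution function, and let $\mathsf g_v$ be the centered Gaussian density of variance $v$, with $\mathsf g_0$ the Dirac mass.

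\emph{Case $\omega>0$.} We apply Dynkin's formula to the process of Lemma \ref{lem:traj}, stopped when it leaves $\{f<\sigma+\delta\}$. By $ii)$, $iii)$ and the hypothesis on $Lw$,
\[
\E w(\tilde x_0)=\E w(\tilde x_\tau)+o(1).
\]
Almost surely $\zeta\ne0$. By \eqref{eq:fall}, we can choose $t_0$ and $K^\pm$ so that, with probability as close to $1$ as we wish, $\Gamma(e^{\omega t_0}\zeta)$ lies in the interior of $K^{\operatorname{sign}\zeta}$. By $iii)$, $\E[\,|w(\tilde x_\tau)-w^\pm|;\ \tilde x_\tau\in K^\pm]\to0$. Together with $i)$, this gives
\[
\E W(y)=w^+\Pb(\zeta>0)+w^-\Pb(\zeta<0).
\]
The density of $y$ is arbitrary, and $\zeta-\xi\cdot y$ is a centered Gaussian variable of variance $v$, independent of $y$. Hence $W=w^-+(w^+-w^-)\int_{-\infty}^{\xi\cdot y}\mathsf g_v$.

Put $A=-\frac12H^{-1}\Lambda^T$. By \eqref{eq:lyap}, $e^{-y\cdot Hy}L_\s^*\theta=\div(e^{-y\cdot Hy}A^T\nabla\theta)$. The first component of $A\xi$ is $\omega\xi_1/(2\beta)$. Integrating by parts, we obtain
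\[
F_\s(W)=(w^+-w^-)\frac{\omega\xi_1}{2\beta}\int\theta'(y_1)\,\mathsf g_v(\xi\cdot y)\,d\nu .
\]
Let $v'=\frac12\xi'\cdot H'^{-1}\xi'$. By \eqref{eq:v}, $v+v'=\xi_1^2/(2\beta)>0$. Therefore
\[
\int \mathsf g_v(\xi\cdot y)e^{-y\cdot Hy}dy'=\frac{\pi^{(d-1)/2}}{(\det H')^{1/2}}\,e^{\beta y_1^2}\,\mathsf g_{v+v'}(\xi_1y_1)=\frac{\pi^{d/2-1}\beta^{1/2}}{\xi_1(\det H')^{1/2}} .
\]
Since $\int\theta'=1$, we get $F_\s(W)=\pi^{d/2}\kappa(\s)(w^+-w^-)$.

\emph{Case $\omega=0$.} The hypothesis on $Lw$ gives $L_\s W=0$ in the sense of distributions. We show that this alone forces $F_\s(W)=0$. Set
\[
\eta_t=e^{t(\Lambda^*)^T}(2\sqrt\beta,0),\qquad v_t=2\int_0^t\eta_r\cdot a\eta_r\,dr,\qquad\zeta_t=\frac{\eta_t}{\sqrt{1+v_t}},\qquad p_t(y)=\Phi(\zeta_t\cdot y).
\]
A direct computation gives $\p_tp_t=L_\s^*p_t$. By \eqref{eq:lyap}, $-\frac12\eta_t\cdot H^{-1}\eta_t=2+v_t$, so
\begin{equation}\label{eq:zeta}
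-\tfrac12\zeta_t\cdot H^{-1}\zeta_t=1+(1+v_t)^{-1}>1 .
\end{equation}
It follows that $\zeta_{t,1}>0$ and that $H+\frac12\zeta_t\zeta_t^T$ is positive definite. It also follows that $y\cdot Hy\ge c_t|y|^2$ on the set $\{y_1\,(\zeta_t\cdot y)\le0\}$. These facts show that $(p_t-\theta)e^{-y\cdot Hy}$ is a Schwartz function. We may thus test the equation $L_\s W=0$ against it, which gives $F_\s(W)=-\int W\p_tp_t\,d\nu$ for all $t$. Integrating in time,
\begin{equation}\label{eq:sub}
t\,|F_\s(W)|\le\|p_t-p_0\|_{L^1(\nu)} .
\end{equation}

To estimate the right-hand side, let $v_t'=\frac12\zeta_t'\cdot H'^{-1}\zeta_t'$. By \eqref{eq:zeta}, $\zeta_{t,1}^2/(1+v_t')=2\beta(1+\eps_t)$, where $\eps_t=(1+v_t)^{-1}(1+v_t')^{-1}$. Integrating first in $y'$, we find
\[
\|p_t-\one_{y_1>0}\|_{L^1(\nu)}=C\int e^{\beta y_1^2}\Phi\big(-\sqrt{2\beta(1+\eps_t)}\,|y_1|\big)dy_1\le C\int\frac{e^{-\beta\eps_ty_1^2}}{1+|y_1|}dy_1\le C\ln(2/\eps_t).
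\]
The matrix $\Lambda^*$ has the same eigenvalues as $\Lambda$. Since $\omega=0$, the quantities $\eta_t$, $v_t$ and $1/\eps_t$ grow at most polynomially in $t$. The right-hand side of \eqref{eq:sub} is therefore $O(\ln t)$, and $F_\s(W)=0$.
\end{proof}

\section{Global construction}\label{sec:glob}

We now suppose that Assumptions \ref{A1}--\ref{A5} hold, and we fix $k\ge2$ with $S=S_k>S_{k+1}$. By Laplace's method,
\begin{equation}\label{eq:lap}
\mu(\Omega_i)=(\pi h)^{d/2}Z_ie^{-2f_i/h}(1+o(1)).
\end{equation}

Fix $i$ and let $\sigma=f_i+S$. We turn $g_i$ into a smooth test function $\psi_i$. Every point of $\{f\le\sigma\}$ other than a saddle point of level $\sigma$ has a neighborhood meeting at most one component of $\{f<\sigma\}$. Remove from $\{f\le\sigma\}$ the balls $B(\s,r/2)$ around these saddle points, with $r$ small. Then $g_i$ extends to a locally constant function near the remaining compact set, with the value $0$ near the local minima of level $\sigma$. In $B(\s,r)$ we use instead the function
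\[
g_i(C_\s^-)+\big(g_i(C_\s^+)-g_i(C_\s^-)\big)\,\theta\big((x-\s)_1/\sqrt h\big).
\]
In the annulus $r/2\le|x-\s|\le r$, we have $|(x-\s)_1|\ge cr$ near $\{f\le\sigma\}$. So the two definitions agree there for small $h$. We obtain a smooth function on a fixed neighborhood of $\{f\le\sigma\}$. Multiplying it by a fixed cutoff equal to $1$ on a smaller neighborhood gives $\psi_i\in C_c^\infty(M,[0,1])$.

The function $\psi_i-\one_{\Omega_i}$ is supported in the union of the shallow components and of a set $\{f\ge\sigma-Ch\}$. Hence
\begin{equation}\label{eq:psi}
\|\psi_i-\one_{\Omega_i}\|_1\le e^{-c/h}\mu(\Omega_i).
\end{equation}
The function $L^*\psi_i$ has two parts. The first comes from the cutoff. It is bounded by a power of $h^{-1}$ and is supported in $\{f\ge\sigma+c\}$. The second is supported in the strips $\{|(x-\s)_1|\le\sqrt h\}\cap B(\s,r)$. There it is $O(1+|x-\s|/\sqrt h)$, and $f\ge\sigma+c|x-\s|^2-Ch$. By rescaling and dominated convergence, uniformly for $|w|\le1$,
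\begin{equation}\label{eq:pair}
-\<w,L^*\psi_i\>=h^{d/2}e^{-2\sigma/h}\Big(\sum_{f(\s)=\sigma}\big(g_i(C_\s^+)-g_i(C_\s^-)\big)F_\s\big(w(\s+\sqrt h\,\cdot)\big)+o(1)\Big).
\end{equation}

We define the quasimodes by
\[
w_j=e^{TL}\psi_j,\qquad T=t_-/h^2\in[t_-,t_+].
\]
They are smooth and take values in $[0,1]$. By Theorem \ref{thm:1} and \eqref{eq:psi},
\begin{gather}
\|w_j-\one_{\Omega_j}\|^2=o(\mu(\Omega_j)),\label{eq:w1}\\
\|(1-\Pi)w_j\|+\|(1-\Pi)Lw_j\|=O(e^{-1/(2h^2)}).\label{eq:w2}
\end{gather}
Differentiating \eqref{eq:energy} at $t=T$ and using Fatou's lemma gives $h\sum_{l\ge1}\|X_lw_j\|^2\le-\<Lw_j,w_j\>$. With \eqref{eq:w2} and $\|L\Pi\|\le1/t_+$, we obtain
\begin{equation}\label{eq:w3}
\|Lw_j\|\le h^{-N}e^{-(2S+f_j)/h},\qquad\sum_{l\ge1}\|X_lw_j\|^2\le h^{-N}e^{-2(S+f_j)/h}.
\end{equation}

\begin{proposition}\label{prop:inter}
The matrices
\[
G_{ij}=\frac{\<w_j,\psi_i\>}{\mu(\Omega_i)},\qquad J_{ij}=-e^{2S/h}\frac{\<Lw_j,\psi_i\>}{\mu(\Omega_i)}
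\]
are bounded as $h\to0$. If $f_j\ge f_i$, then $G_{ij}\to\delta_{ij}$ and $J_{ij}\to\cM_{ij}$.
\end{proposition}

\begin{proof}
Boundedness follows from $|w_j|\le1$ together with \eqref{eq:lap}, \eqref{eq:psi} and \eqref{eq:pair}. Now let $f_j\ge f_i$, so that $\mu(\Omega_j)=O(\mu(\Omega_i))$. The limit of $G_{ij}$ follows from \eqref{eq:psi} and \eqref{eq:w1}.

Let $\sigma=f_i+S$. We check the hypotheses of Proposition \ref{prop:flux} for $w_j$ at the saddle points of level $\sigma$. By \eqref{eq:w3},
\[
\|Lw_j\|_{L^2(\{f\le\sigma+S/2\},\,dx)}\le h^{-N}e^{-S/(2h)} .
\]
Regarding $w_j$ as a function independent of time, \eqref{eq:w3} also gives $\cD(w_j)\le h^{-N}e^{-2\sigma/h}$.

For a component $C$ of $\{f<\sigma\}$, let $x_C$ be a minimum point of $f$ in $C$. Let $\hat w_j(C)$ be the mean of $w_j$ over $Q(x_C)$. If $K\subset C$ is compact, there is $\delta>0$ such that all points of $K$ are joined to $x_C$ within $\{f\le\sigma-\delta\}$. Lemma \ref{lem:chain} then gives
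\begin{equation}\label{eq:flat}
\|w_j-\hat w_j(C)\|^2_{L^2(K,\,dx)}\le h^{-N}e^{-2\delta/h}.
\end{equation}
So Proposition \ref{prop:flux} applies. With \eqref{eq:lap} and \eqref{eq:pair}, it yields
\[
J_{ij}=Z_i^{-1}\cE_{f_i}(g_i,\hat w_j)+o(1).
\]

Suppose that $C$ is deep or critical. Then $C$ is either equal to $\Omega_j$ or disjoint from it. Take for $K$ a compact neighborhood of $x_C$ in $C$. Then $\mu(K)\ge c\mu(\Omega_j)$, and \eqref{eq:flat} gives $\|w_j-\hat w_j(C)\|_K^2=o(\mu(K))$. Comparing with \eqref{eq:w1}, we see that $\hat w_j(C)\to1$ if $C=\Omega_j$, and $\hat w_j(C)\to0$ otherwise.

The values of $\hat w_j$ on the shallow components play no role. Indeed, by minimality, $\cE_{f_i}(g_i,g)=0$ for every $g$ supported on these components. Hence $\cE_{f_i}(g_i,\hat w_j)$ tends to $\cE_{f_i}(g_i,g_j)$ if $f_j=f_i$, and to $0$ if $f_j>f_i$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

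Let $\tilde G$ and $\tilde J$ be defined like $G$ and $J$, with $\Pi w_j$ in place of $w_j$. By \eqref{eq:w2}, they also satisfy the conclusions of Proposition \ref{prop:inter}. Group the indices according to the value of $f_i$, in increasing order. Every limit point of $\tilde G$ is then block triangular with identity diagonal blocks. Every limit point of $\tilde J$ is block triangular, of the same type, with the diagonal blocks of $\cM$.

In particular $\tilde G$ is invertible for small $h$, so the $\Pi w_j$ form a basis of $\Ran\Pi$. In this basis, the matrix of $-e^{2S/h}L$ is $\tilde G^{-1}\tilde J$. This matrix is bounded, and all its limit points are block triangular with the diagonal blocks of $\cM$. Its characteristic polynomial therefore converges to that of $\cM$. \qed

\subsection{Proof of Corollary \ref{cor}}

Suppose first that Assumption \ref{A3} holds. Then $i)$ is contained in Theorem \ref{thm:1}. For $ii)$, note that $\mu(\Omega_i)$ and $\mu(\Omega_j)$ are comparable when $f_i=f_j$. By \eqref{eq:psi}, \eqref{eq:w1} and \eqref{eq:w2}, the probability in question equals
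\[
\mu(\Omega_i)^{-1}\<e^{te^{2S/h}L}\Pi w_j,\psi_i\>+o(1)=\big(\tilde Ge^{-t\tilde G^{-1}\tilde J}\big)_{ij}+o(1).
\]
By the block triangular structure, this tends to $(e^{-t\cM})_{ij}$.

Suppose now that \eqref{eq:mild} holds. We add noise at high energy. Let $E$ be larger than all critical values of $f$. Let $\chi\in C^\infty(\R,[0,1])$ vanish on $(-\infty,E]$ and equal $1$ on $[E+1,\infty)$. Set
\[
X=\chi(f)\frac{\nabla f}{|\nabla f|^2},\qquad L^E=L-hX^*X=L+hX^2+(h\div X-2\chi(f))X .
\]
By \eqref{eq:mild}, $X$ and $\div X$ are bounded. So $L^E$ satisfies Assumption \ref{A1}. It satisfies Assumption \ref{A2} because its drift differs from $X_0$ by a multiple of the new noise field $X$. Assumptions \ref{A4} and \ref{A5}, when they hold, are preserved, and $\cM$ is unchanged.

Let $u$ be smooth and bounded, with $Xu\in L^2(\mu)$. Integrating by parts,
\[
\int X(\chi(f)u^2)\,d\mu=\int\chi(f)u^2\big(2h^{-1}\chi(f)-\div X\big)d\mu .
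\]
This gives $\|\chi(f)u\|^2\le Ch^2\|Xu\|^2+Ch\|u\|^2$, and hence \eqref{eq:hardy} for $L^E$ with $K=\{f\le E+1\}$. The corollary therefore holds for $L^E$.

The processes generated by $L$ and $L^E$ can be coupled so that they coincide until they reach $\{f\ge E\}$. Let $\varphi=\chi(f+1)$, which vanishes on $\{f\le E-1\}$ and equals $1$ on $\{f\ge E\}$. By Dynkin's formula and the invariance of $\mu$,
\[
\int\Pb_x\big(\exists s\le t,\ f(x_s)\ge E\big)\,d\mu(x)\le\|\varphi\|_1+t\|L\varphi\|_1\le(1+t)h^{-N}e^{-2(E-1)/h}.
\]
For $E$ large, this is negligible on the time scales involved in $i)$ and $ii)$. Both statements thus pass from $L^E$ to $L$. \qed

\appendix

\section{Labeling of the wells}\label{app:wells}

\begin{lemma}\label{lem:wells}
Suppose that $f$ satisfies Assumption \ref{A1}.
\begin{itemize}
\item[$i)$] Distinct $\ell$-wells are disjoint. The number $n(\ell)$ is finite and non-increasing, and it equals $1$ for large $\ell$.
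\item[$ii)$] If $S_k>S_{k+1}$, then $n(\ell)=k$ for every finite $\ell\in(S_{k+1},S_k]$.
\item[$iii)$] Let $S_{k+1}<\ell<\ell_0\le S_k$, with $\ell_0$ finite. Let $\Omega_1,\dots,\Omega_k$ be the $\ell_0$-wells, and let $\m_i$ be a minimum point of $f$ in $\Omega_i$. Then every $x\in M$ is joined by a path in $\{f<f(x)+\ell\}$ to some $\m_i$ with $f(\m_i)\le f(x)$. If $x\in\Omega_i$, one can take this index $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Two components of open sublevel sets are either disjoint or nested. If an $\ell$-well with minimum $c$ meets one with minimum $c'\ge c$, it is contained in it. Then $c'=c$ and the two wells coincide.

Each $\ell$-well contains a ball centered at a critical point, with a radius depending only on $\ell$. So $n(\ell)$ is finite. If $\ell<\ell'$, each minimum point of an $\ell'$-well lies in an $\ell$-well contained in it. So $n$ is non-increasing. Sublevel sets above the largest critical value are connected, which completes the proof of $i)$.

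By definition, $n=k$ on $(S_{k+1},S_k)$. For $\ell<\ell'$ in this interval, each $\ell'$-well therefore contains exactly one $\ell$-well, and the two have the same minimum. If $S_k$ is finite, the unions of these $k$ increasing families are $k$ distinct $S_k$-wells. Indeed, any path in $\{f<c+S_k\}$ lies in $\{f<c+\ell\}$ for some $\ell<S_k$. This proves $ii)$.

For $iii)$, the components of $\{f<f(\m_i)+\ell\}$ containing $\m_i$ are $k$ distinct $\ell$-wells, so they are all the $\ell$-wells. Let $C$ be the component of $\{f<f(x)+\ell\}$ containing $x$. A minimum point of $f$ in $C$ lies in an $\ell$-well contained in $C$. Hence $C$ contains some $\m_j$ with $f(\m_j)\le f(x)$. If $x\in\Omega_i$, then either $C\subset\Omega_i$, which forces $j=i$, or $\Omega_i\subset C$. In both cases $\m_i\in C$ and $f(\m_i)\le f(x)$.
\end{proof}

\section{Some technical results}\label{app:tech}

We denote by $|\cdot|_s$ the norm of $H^s(\R^n)$ and by $(\cdot,\cdot)$ the scalar product of $L^2(\R^n)$. Adjoints are taken in this space. With $P=Y_0+\sum_{j\ge1}Y_j^2$, we put
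\[
[v]=|v|_0+\sum_{j\ge1}|Y_jv|_0+|Pv|_0 .
\]
The following estimate is due to Kohn \cite{Ko}. We recall its proof because we need the constant to be uniform.

\begin{lemma}\label{lem:kohn}
Given $n,d',r$, there exist $q,C$ with the following property. If $Y_0,\dots,Y_{d'}$ are supported in $Q_3$ and have $C^q$ norms at most $1$, then every bracket $Y$ of length $l\le r$ satisfies
\[
|Yv|_{s_l-1}\le C[v]\qquad\text{for all }v\in C_c^\infty(\R^n),\quad\text{where }s_l=2\cdot4^{-l}.
\]
\end{lemma}

\begin{proof}
All the operators below are real pseudodifferential operators built from the $Y_j$ and from powers of $\<D\>$. Their norms are controlled by finitely many derivatives of the coefficients. We first show that, if $W$ has order $m\in[0,1]$, then
\begin{equation}\label{eq:kohn}
|(Y_jv,Wv)|\le C[v]\big([v]+|Wv|_m\big),\qquad0\le j\le d' .
\end{equation}
This is clear for $j\ge1$. For $j=0$, write
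\[
(Y_0v,Wv)=(Pv,Wv)-\sum_{j\ge1}(Y_jv,Y_j^*Wv).
\]
We have $PW=WP+\sum_{j\ge1}W_jY_j+W_0$, with $W_0,\dots,W_{d'}$ of order $m$. Hence $|PWv|_{-m}\le C[v]$. The energy inequality $\sum_{j\ge1}|Y_jw|_0^2\le2|(Pw,w)|+C|w|_0^2$, applied to $w=Wv$, gives $|Y_jWv|_0\le C([v]+|Wv|_m)$. This proves \eqref{eq:kohn}.

Taking $W=\<D\>^{-1}Y_j$ and $m=0$ proves the case $l=1$. Now assume the estimate for $Y$ with exponent $4s$. Let $Y'=[Y_j,Y]$ and $T=\<D\>^{2s-2}Y'$, which has order $2s-1$. The operator $Y_j^*T+TY_j$ also has order $2s-1$, so
\[
|Y'v|_{s-1}^2=(Y_jYv,Tv)-(YY_jv,Tv)=-\big(Y_jv,(T^*Y+Y^*T)v\big)+O([v]^2).
\]
The operator $W=T^*Y+Y^*T$ has order $2s$, and $|Wv|_{2s}\le C(|Yv|_{4s-1}+|v|_0)\le C[v]$. We conclude by \eqref{eq:kohn}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:poinc}}

Inverting the matrix $\sum_YYY^T$, we write $\p_i=\sum_Yc_{i,Y}Y$. Any fixed number of derivatives of the $c_{i,Y}$ is bounded by a power of $\Theta$, provided that $q$ is large. We cut off the fields outside $Q_2$ and apply Lemma \ref{lem:kohn} to $Y_0/(C\Theta)^2$ and $Y_j/(C\Theta)$. With $s=s_r$, this gives
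\begin{equation}\label{eq:subell}
|\nabla v|_{s-1}\le\Theta^N[v]\qquad\text{for all }v\in C_c^\infty(Q_2).
\end{equation}

Let $D=\sum_{j\ge1}\|Y_ju\|_{L^2(Q_2)}+\|Pu\|_{L^2(Q_2)}$ and $m(\rho)=\inf_c\|u-c\|_{L^2(Q_\rho)}$. Let $1\le\rho<\rho'\le2$ and $\Theta'=\Theta/(\rho'-\rho)$. Take a standard cutoff $\chi\in C_c^\infty(Q_{\rho'})$ equal to $1$ on $Q_\rho$. We apply \eqref{eq:subell} to $v=\chi(u-c)$, where $c$ is the mean of $u$ over $Q_{\rho'}$, and we obtain
\[
|\chi\nabla u|_{s-1}\le\Theta'^N\big(m(\rho')+D\big).
\]

In a weaker norm the term $m(\rho')$ can be dispensed with. Expand each bracket into products of fields, and replace $Y_0u$ by $Pu-\sum_{j\ge1}Y_j(Y_ju)$. This expresses $\p_iu$ through differential operators of order at most $r$ applied to $Pu$ and to the $Y_ju$, $j\ge1$. Hence
\[
|\chi\nabla u|_{-r}\le\Theta'^ND .
\]

Ne\v{c}as' inequality \cite[Chapter IV]{BF} states that $m(\rho)\le C\|\nabla u\|_{H^{-1}(Q_\rho)}$, and $C$ is uniform for $\rho\in[1,2]$ by scaling. Splitting the frequencies at $\<\xi\>=R\ge1$, we get
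\[
m(\rho)\le C|\chi\nabla u|_{-1}\le CR^{-s}|\chi\nabla u|_{s-1}+CR^{r}|\chi\nabla u|_{-r}.
\]
Choosing for $R$ a large power of $\Theta'$ yields
\[
m(\rho)\le\tfrac12m(\rho')+\Big(\frac{\Theta}{\rho'-\rho}\Big)^ND .
\]
We iterate this inequality along $\rho_j=2-\tau^j$, where $\tau^N=3/4$. Since $m(2)$ is finite and $\sum_j2^{-j}\tau^{-jN}$ converges, we obtain $m(1)\le C\Theta^ND$. \qed

\end{document}
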